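# A counterexample to Schützenberger's factorization conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Over every finite alphabet $A$ with at least two letters we construct a finite maximal code $C$ that has no factorization $C-1=P(A-1)S$ with $P$ and $S$ nonnegative. This disproves Schützenberger's factorization conjecture. The code contains $a^2$, so the conjecture fails already for codes containing $a^p$ with $p$ prime, the class studied by De Felice. We also extend De Felice's positive theorems from prime exponents to prime-power exponents.

## 1. Background and results

We identify a set of words with its characteristic series in noncommuting variables. The empty word is $1$, and $(f,x)$ is the coefficient of the word $x$ in $f$. Inequalities between series are coefficientwise. We write
$$t=\sum_{\alpha\in A}\alpha ,$$
and $f^*=(1-f)^{-1}$ when $f$ has no constant term. Thus $t^*$ is the sum of all words.

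A *factorization* of a finite maximal code $C$ is a pair $P,S\in\mathbb Z\langle A\rangle$ with $C-1=P(t-1)S$. Taking inverses, this is equivalent to
$$S\,C^*P=t^*. \tag{1}$$
The factorization is *positive* if $P,S$ or $-P,-S$ have coefficients $0,1$. By (1), it suffices that they be nonnegative. Schützenberger's **factorization conjecture** states that every finite maximal code has a positive factorization (see [1]).

### Previous results

Reutenauer [8] proved that every finite maximal code has a factorization over $\mathbb Z$. Now let $A=\{a,b\}$, and let $m$ be the largest number of $b$'s in a word of $C$. The conjecture was proved in the following cases:

- $m=1$ (Restivo [7]), $m=2$ (De Felice and Reutenauer [6]) and $m=3$ (De Felice [3]);
- $b^m\in C$, with $m$ prime or $m=4$ (Zhang and Gu [9]);
- $m=4$ and $a^p\in C$, with $p$ prime (De Felice [4]).

The paper [4] also considers the condition
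$$(S,xba^j)\ne0\ \Longrightarrow\ (S,a^j)\neq0\qquad(x\in A^*,\ j\ge0). \tag{$\dagger$}$$
It shows that if $a^p\in C$ with $p$ prime and $(\dagger)$ holds, then $(P,S)$ is positive, provided that $S\ge0$ or that each word of $S$ has at most one $b$. It asks whether $(\dagger)$ can be dropped when $S\geq0$ (Remark 4.1). It also suggests that a prime exponent alone may force every factorization to be positive (Section 9).

Later work [2, 5, 10] concerns weaker statements, notably the triangle conjecture. The factorization conjecture is recorded as open in [5], and I know of no subsequent resolution.

### New results

**Theorem 1.** *Let $A$ be a finite alphabet containing distinct letters $a,b$. There is a finite maximal code $C$ over $A$, with $a^2\in C$, such that:*

1. *there are no polynomials $P',S'$ with nonnegative real coefficients satisfying $C-1=P'(t-1)S'$;*
2. *$C$ has a factorization $(P,S)$ in which $S$ has coefficients $0,1$ and $P$ has a coefficient $-1$.*

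So the factorization conjecture is false, and both questions from [4] have negative answers.

For the second theorem, let $f_i$ denote the part of $f$ supported on words with exactly $i$ letters $b$.

**Theorem 2.** *Let $(P,S)$ be a factorization of a finite maximal code $C$ over $\{a,b\}$, and let $a^n\in C$.*

1. *For arbitrary $n$, if $P_0,S_0\ge0$ and $(\dagger)$ holds, then $P\ge0$.*
2. *If $n$ is a prime power, then $(P,S)$ is positive in each of these cases:*
   - *$S\ge0$ and $(\dagger)$ holds;*
   - *$S=S_0+S_1$ and $(\dagger)$ holds;*
   - *every word of $C$ has at most four $b$'s.*

Theorem 2 contains Theorems 4.1–4.4 of [4]. Nothing here decides the commutative equivalence conjecture or the triangle conjecture.

The idea behind Theorem 1 is to choose $P$ with a negative coefficient such that $Y=P(1-t+t^2)$ is nonnegative. Since $Y=P+P(t-1)t$, we can use $Y$ in place of $P$ while building the code. Sections 2–4 construct the code, Section 5 rules out positive factorizations, and Section 6 proves Theorem 2. No computer calculation is needed.

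## 2. The polynomial $P$

Define the words
$$c=a^{12},\qquad s=c\,ba,\qquad v=s\,bbaba,\qquad w=cv,\qquad e=bbab,$$
of lengths $12,14,19,31,4$. Define the polynomials
$$U=1+t^3,\qquad \Sigma=s+cw,$$
$$M=1+\Sigma+(U-c)we+cwe(t+t^3), \tag{2}$$
$$P=M(1+t)+\Sigma b^2. \tag{3}$$
Expanding gives
$$P=1+t+\Sigma(1+t+b^2)+Uwe(1+t)+cwe(-1+t^2+t^3+t^4). \tag{4}$$
All summands except the last have degree at most $45$. Hence the homogeneous part of $P$ of degree $47$ is $-cwe$.

Put
$$D=P(t-1)=M(t^2-1)+\Sigma b^2(t-1), \tag{5}$$
$$Y=P(1-t+t^2)=P+Dt.$$
To expand $Y$, use
$$(1+t)(1-t+t^2)=1+t^3,\qquad (-1+t+t^3)(1+t^3)=-1+t+t^4+t^6,$$
and set
$$B=(1+t+b^2)(1-t+t^2)=1+b^2+(t^2-b^2)t+b^2t^2 .$$
Then $B$ is a set of words of length at most $4$, and it contains $e$. We obtain
$$Y=U+sB+cw\big((B-e)+e(t+t^4+t^6)\big)+Uwe(1+t^3). \tag{6}$$
In particular $Y\ge U\ge1$.

## 3. Good polynomials

Call $f\in\mathbb Z\langle A\rangle$ **good** if $f+DQ\ge0$ for some $Q\in\mathbb N\langle A\rangle$. The following rules are immediate.

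- Nonnegative polynomials are good, and sums of good polynomials are good.
- If $f$ is good and $g\in\mathbb N\langle A\rangle$, then $fg$ is good.
- If $f+DQ$ is good and $Q\in\mathbb N\langle A\rangle$, then $f$ is good.

Since $P+Dt=Y$, the polynomials $P$, $P-1$, $P-U$ and $P-Y$ are good.

A *suffix code* is a set of nonempty words none of which is a proper suffix of another. The next lemma uses the standard tree representation of such a code [1].

**Lemma 3.** *Let $V$ be a nonempty finite suffix code, and let $H$ be the set of proper suffixes of its words, including $1$. For $x\in V$, let $K_x$ be a polynomial such that $P-K_x$ is good. Then $P+DH-\sum_{x\in V}K_xx$ is good.*

*Proof.* The polynomial $1+(t-1)H$ is the set $AH\setminus H$, which contains $V$. Write it as $V+R$ with $R\ge0$. Then
$$P+DH-\sum_{x\in V}K_xx=PR+\sum_{x\in V}(P-K_x)x,$$
and the right side is good. ∎

Taking $V=\{c\}$ and $K_c=1$ shows that $P-c$ is good.

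Write $A^{\le k}$ for the set of words of length at most $k$.

**Lemma 4.** *The following sets are suffix codes, and the unions are disjoint:*
$$V=\{c,b^{12}\}\cup sA^{\le4}\cup wA^{\le10},\qquad V'=sA^{\le4}\cup AvA^{\le4}.$$

*Proof.* Consider the words $sy=a^{12}ba\,y$ with $|y|\le4$, and $vy=a^{12}babbaba\,y$ with $|y|\le10$. The former have length at most $18$ and the latter at least $19$. Each contains $a^{12}$ only as a prefix, and none ends in $b^{12}$. Hence
$$\{a^{12},b^{12}\}\cup sA^{\le4}\cup vA^{\le10}$$
is a suffix code. A suffix code remains one when words are deleted, or when a word $x$ is replaced by $cx$ or by the set $Ax$. Both $V$ and $V'$ arise in this way. ∎

**Lemma 5.** *The following polynomials are good:*

1. *$U-c$;*
2. *$M$, $\;M-1$, $\;M-\Sigma$ and $M-1-cwet$;*
3. *$Mt+1-Kc-Yb^{12}$, and hence also $Mt+1-Kc$, for $K\in\{c,U\}$.*

*Proof.* Let $V$ be as in Lemma 4. Call $f$ *admissible* if $f=\sum_{x\in V}K_xx$ with every $K_x\in\{0,1,c,U,Y\}$. For such $f$, Lemma 3 shows that
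$$P+DH-f=(Y-f)+D(H-t)$$
is good. We have $H\ge t$ because $sA\subseteq V$. Thus both $P-f$ and $Y-f$ are good.

(1) By (6), $U-c=Y-f$, where
$$f=c+sB+c\cdot w\big((B-e)+e(t+t^4+t^6)\big)+U\cdot we(1+t^3).$$
The sets $B-e$, $\;e(t+t^4+t^6)$ and $e(1+t^3)$ are pairwise disjoint subsets of $A^{\le10}$. So $f$ is admissible.

(2) By equation (2), each listed polynomial is $(U-c)we$ plus a nonnegative polynomial.

(3) By equation (3), $Mt+1=P-(M-1)-\Sigma b^2$. Therefore
$$Mt+1-Kc-Yb^{12}=cwe+(P-f),$$
where
$$f=s(1+b^2)+c\cdot w(1+b^2+et+et^3)+U\cdot we+K\cdot c+Y\cdot b^{12}.$$
This $f$ is admissible too. ∎

## 4. Construction of the code

Define the sets
$$E=1+t^2-a^2,\qquad \Omega=1+b^2E,\qquad X=(s+tv)\Omega .$$
All their words have even length, and $e\in\Omega$. The set $X$ is contained in $V'$, so it is a suffix code.

Let $T$ be the set consisting of

- all even-length suffixes of words of $btE$, and
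- all proper even-length suffixes of words of $X$.

The set $T$ contains $1$ and is closed under deleting the first two letters of a nonempty word. Hence
$$\Lambda=1+(t^2-1)T$$
is the set $A^2T\setminus T$. It does not contain $1$. Let $\Lambda_b$ be the set of words of $\Lambda$ that begin with $bb$.

**Lemma 6.** *There are $\Lambda',N\in\mathbb N\langle A\rangle$ without constant term such that*
$$\Lambda=a^2+\Lambda_b+s\Omega+tv\Omega+\Lambda', \tag{7}$$
$$b^2T=(\Omega-1)+\Lambda_b, \tag{8}$$
$$\Sigma b^2tT=v\Omega+cwetE+N. \tag{9}$$

*Proof.* No word of $btE$ or $X$ ends in $aa$. Thus $a^2\notin T$, and so $a^2\in\Lambda$. Clearly $X\subseteq A^2T$. Also $X\cap T=\emptyset$, because $X$ is a suffix code whose words are longer than those of $btE$. So $X\subseteq\Lambda$. Every word of $X$ has second letter $a$ and length greater than $2$, so $\{a^2\}$, $\Lambda_b$ and $X$ are disjoint. This proves (7).

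Next, cut $s$ and $\alpha v$, for $\alpha\in A$, into blocks of two letters:
$$s=(aa)^6(ba),\qquad \alpha v=(\alpha a)(aa)^5(ab)(ab)(ba)(ba).$$
No block is $bb$. So a word of $T$ beginning with $bb$ is a suffix of a word of $\Omega$ or of $btE$. The words of $T$ beginning with $bb$ are therefore exactly those of $b^2E=\Omega-1$. They lie in $b^2T$, since $E\subseteq T$. The remaining words of $b^2T$ form $\Lambda_b$. This proves (8).

Finally, $ba\Omega\subseteq T$ and $btE\subseteq T$. Hence
$$v\Omega=sb^2a\,(ba\Omega)\le sb^2tT,\qquad cwetE=cwb^2a\,(btE)\le cwb^2tT .$$
Adding these inequalities gives (9). ∎

For $\omega\in\Omega$, put $K_\omega=U$ if $\omega=e$, and $K_\omega=c$ otherwise. Since $w=cv$,
$$\sum_{\omega\in\Omega}K_\omega c\,v\omega=cw\Omega+(U-c)we. \tag{10}$$
The central identity is
$$
\begin{aligned}
1+DT={}&a^2+(M-1-cwet)a^2+(M-\Sigma)\Lambda_b+(M-1)s\Omega\\
&+M\Lambda'+\sum_{\omega\in\Omega}(Mt+1-K_\omega c)\,v\omega+N .
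\end{aligned}\tag{11}
$$
To check it, apply (7), (9) and (10) to the right side. This gives
$$M\Lambda+\Sigma b^2tT-\Sigma(\Lambda_b+\Omega)-(U-c)we-cwet(a^2+E).$$
We have $\Lambda_b+\Omega=b^2T+1$ by (8), and $a^2+E=1+t^2$. By (2), the expression therefore equals
$$M\Lambda+\Sigma b^2(t-1)T-(M-1),$$
which is $1+DT$ by (5).

By Lemma 5, every summand on the right of (11) has the form $fg$, where $f$ is good and $g\ge0$ has no constant term. This remains true after we remove the first summand $a^2$ and subtract $Yb^{12}v$ from the summand with $\omega=1$. Thus
$$1+DT=a^2+Yb^{12}v+\sum_i f_ig_i$$
for finitely many such pairs $f_i,g_i$. Choose $Q_i\in\mathbb N\langle A\rangle$ with $f_i+DQ_i\ge0$, and define
$$S=T+\sum_iQ_ig_i,\qquad C=1+P(t-1)S .$$
Then $S\ge0$, $\;(S,1)=1$, $\;(C,1)=0$, and
$$C\ \ge\ a^2+Yb^{12}v\ \ge\ 0. \tag{12}$$

**Proposition 7.** *$C$ is a finite maximal code containing $a^2$, and $S$ has coefficients $0,1$.*

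*Proof.* Inverting $1-C=P(1-t)S$ gives $SC^*P=t^*$. Multiplying on the right by $1-t+t^2$ gives
$$S\,C^*\,Y=t^*-t .$$
The three factors on the left have nonnegative integer coefficients and constant term $1$. So each has coefficients $0,1$.

For $C^*$, this says that $C$ is a set and that every word has at most one factorization into words of $C$. Hence $C$ is a finite code.

Substituting $1/|A|$ for every letter in $C=1+P(t-1)S$ gives $\sum_{x\in C}|A|^{-|x|}=1$. By the Kraft–McMillan inequality, no word can be added to $C$, so $C$ is maximal. ∎

Together with (4), this proves part 2 of Theorem 1.

## 5. The code has no positive factorization

Suppose that $C-1=P'(t-1)S'$, where $P',S'$ are polynomials with nonnegative real coefficients. After rescaling, both have constant term $1$. Sending all letters other than $a,b$ to $0$ preserves both factorizations as well as (4), (6) and (12). So we may assume $A=\{a,b\}$.

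We will show that $P'$ and $P$ have the same commutative image.

**Step 1: the parts without $b$.** Put $L=S'C^*\ge0$. By (1), $LP'=t^*$, so $L\le t^*$. Also $LC\le L$. By (12), $LYb^{12}v\le t^*$, and therefore
$$LY\le t^*. \tag{13}$$

A code contains at most one power of $a$, so $C_0=a^2$. Hence
$$P_0S_0=P'_0S'_0=1+a.$$
Since $P_0=1+a$, we have $S_0=1$.

If $S'_0=1+a$, then $L_0=a^*$. As $Y_0=1+a^3$, this gives $(LY,a^3)=2$, contradicting (13). Thus
$$S'_0=S_0=1,\qquad P'_0=P_0=1+a. \tag{14}$$

**Step 2: $P'$, $P$ and $Y$ agree at $a=b=\tfrac12$.** Choose $k$ greater than the degrees of $P,S,P',S'$, and put
$$G=\sum_{x\in A^*}(C^*,a^kx)\,x .$$
Let $|x|\ge k$, and consider the coefficient of $a^kx$ in $SC^*P=t^*$. The factor from $S$ is a prefix of $a^k$, so it is empty by (14). The factor from $P$ is a suffix of $x$. Hence $(GP,x)=1$, and in the same way $(GP',x)=1$. Thus $GP-t^*$ and $GP'-t^*$ are polynomials.

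Let $\theta$ be the substitution $a,b\mapsto z/2$, with values in $\mathbb R[[z]]$. Then
$$q=(1-z)\theta(G)\theta(P),\qquad q'=(1-z)\theta(G)\theta(P')$$
are polynomials with $q(1)=q'(1)=1$. Since $q\,\theta(P')=q'\,\theta(P)$, we get
$$\theta(P')(1)=\theta(P)(1)=\theta(Y)(1). \tag{15}$$

**Step 3: $P'$ divides $Y$.** By (13), the series $F=t^*-LY$ is nonnegative. Since $P'(1-t)L=(1-C)C^*=1$, we have
$$P'(1-t)F=P'-Y .$$
By (15), the series
$$\theta(P')\,\theta(F)=\frac{\theta(P')-\theta(Y)}{1-z}$$
is a polynomial. Both factors on the left are nonnegative, and $\theta(P')$ has constant term $1$. So $\theta(F)$ is a polynomial. As $F\ge0$, the series $F$ is itself a polynomial, and
$$Y=P'\big(1+(t-1)F\big). \tag{16}$$

**Step 4: identifying the quotient.** Denote commutative images by bars. Regard $\mathbb R[a,b]$ as $\mathbb R[t][a]$ through $b=t-a$. Put $Z=1+(t-1)\bar F$, so that $\bar Y=\bar P'Z$ by (16).

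The image of $cwe$ is $a^{40}(t-a)^7$. By (4), $\bar Y$ has degree $47$ in $a$, with leading coefficient
$$-(-1+t^2+t^3+t^4)(1-t+t^2).$$
This does not vanish at $t=1$. Hence the leading coefficient of $Z$, as a polynomial in $a$, does not vanish at $t=1$ either.

On the other hand, the coefficient in $Z$ of every positive power of $a$ is divisible by $t-1$. Therefore $Z$ has degree $0$ in $a$, that is, $Z\in\mathbb R[t]$.

Now set $b=0$, so that $t=a$. By (14), $1+a^3=(1+a)Z(a)$. Thus $Z=1-t+t^2$, and consequently $\bar P'=\bar P$.

But by (4), the coefficient of $a^{40}b^7$ in $\bar P\in\mathbb R[a,b]$ is $-1$. This contradicts $P'\ge0$ and completes the proof of Theorem 1. ∎

## 6. Proof of Theorem 2

In this section $C,P,S$ are as in Theorem 2. The part of $C-1=P(t-1)S$ without $b$ gives
$$P_0S_0=1+a+\dots+a^{n-1}.$$

**Part 1.** We have $P_0=\sum_{i\in I}a^i$ and $S_0=\sum_{j\in J}a^j$, where addition maps $I\times J$ bijectively onto $\{0,\dots,n-1\}$. Put
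$$\Gamma=\{i-rn: i\in I,\ r\ge1\}.$$
Then addition maps $\Gamma\times J$ bijectively onto the negative integers.

Define a linear map $\psi$ on polynomials as follows. For a word $x$ that is empty or ends in $b$, let
$$\psi(xa^k)=\sum_{\gamma\in\Gamma,\ k+\gamma\ge0}xa^{k+\gamma}.$$
The map $\psi$ preserves nonnegativity. The bijection above gives
$$\psi(xa^j)=0\quad(j\in J),\qquad \psi(xa^kS_0)=x\sum_{0\le r<k}a^r .$$
Hence $\psi\big(f(a-1)S_0\big)=f$ for every polynomial $f$. Now write
$$C=P(a-1)S_0+\big[\,1+PbS_0+P(t-1)(S-S_0)\,\big].$$
By $(\dagger)$, and since $0\in J$, the map $\psi$ annihilates every word in the bracket. Thus $P=\psi(C)\ge0$.

**Part 2.** We first normalize signs. Along any ray from the origin in the quadrant $a,b\ge0$, the function $\bar C$ is a polynomial with nonnegative coefficients and no constant term, and it equals $1$ where $t=1$. Hence
$$\bar P\bar S=\frac{\bar C-1}{t-1}$$
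is strictly positive on the closed quadrant. Replacing $(P,S)$ by $(-P,-S)$ if necessary, we may assume that $\bar P$ and $\bar S$ are both positive there.

Then $P_0$ and $S_0$ have constant term $1$. Since $n$ is a power of a prime $p$, they are products of cyclotomic polynomials $\Phi_{p^i}(a)$ with $i\geq1$. So $P_0,S_0\ge0$.

Let $P_k$ and $S_h$ be the nonzero components of largest index. The coefficients of $C_{k+h+1}=P_kbS_h$ are the products of those of $P_k$ and $S_h$. So all nonzero coefficients of $P_k$ and $S_h$ have the same sign. Taking $a=1$ and $b\to\infty$ shows that this sign is positive.

In particular, $S\ge0$ whenever $h\le1$. The first two cases now follow from Part 1.

In the third case $k+h\le3$. Reversing all words if necessary, we may assume $h\le1$, so $S\ge0$. If $h=0$, then $(\dagger)$ holds and Part 1 applies.

If $h=1$, then $k\le2$, and only $P_1$ could have a negative coefficient. We use the next-to-top component of $C$, as in [3]. Suppose that $(P_1,x)=\varepsilon<0$. Write
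$$Q=\sum_i(P_2,xba^i)\,a^i\ge0,\qquad S_1=\sum_jR_j(a)\,ba^j,\quad R_j\ge0 .$$
Collecting the words of $xba^*ba^j$ in $C_3=P_1bS_1+P_2(a-1)S_1+P_2bS_0$ gives
$$\big(\varepsilon+(a-1)Q\big)R_j+(S_0,a^j)\,Q\ \ge\ 0 .$$
If $R_j\ne0$, the lowest nonzero coefficient of the first product is negative, so $(S_0,a^j)\ne0$. Thus $(\dagger)$ holds. Part 1 then gives $P\ge0$, contradicting $\varepsilon<0$. ∎
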